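% Claude. Autonomous unpublished manuscript
\documentstyle{amsppt}
\magnification=\magstep1
\NoBlackBoxes
\TagsOnLeft
\topmatter
\title Almost Flat Modules, the $X$ Complex, and Integrality of the
Gauss-Manin Connection \endtitle
\abstract We prove an index theorem for the Gauss-Manin connection on the
periodic cyclic homology of any family of smooth and proper $DG$ algebras
over a smooth complex variety: after parallel transport, Chern characters of
modules over different fibres pair to integers. It follows that every
monodromy operator has integral supertrace, and that the connection preserves
a lattice as soon as one fibre is a semiorthogonal component of a smooth
projective variety.
\endabstract
\endtopmatter
\rightheadtext{Integrality of the Gauss-Manin connection}
\document

\subhead 1\quad Introduction \endsubhead

The purpose of this article is to show that parallel transport in periodic
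cyclic homology has integrality properties which, for a family of projective
varieties, one deduces from topology. A noncommutative algebra has no
underlying space. We work instead with the $X$ complex of its bar
construction.

Hochschild cochains operate on the cyclic complex. These operations were
studied by Nest and Tsygan in connection with index theorems [15], and
Khalkhali [9] derived operations of this kind from Quillen's description of
the cyclic bicomplex as an $X$ complex [18]. Their most basic instance is the
Cartan homotopy formula. Getzler [5] used it to define a flat connection on
the periodic cyclic homology of a family of algebras, which generalizes the
classical Gauss-Manin connection.

The classical connection preserves integral cohomology, by Ehresmann's
theorem. Katzarkov, Kontsevich and Pantev [7] conjectured that the periodic
cyclic homology of every smooth and proper $DG$ algebra has a natural
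rational structure. Blanc [1] constructed a candidate, topological
$K$-theory, formulated the lattice conjecture, and asked how his Chern
character behaves with respect to Getzler's connection. The lattice
conjecture is known for semiorthogonal components of varieties and for some
other classes of algebras [1,10]. If a whole family is a semiorthogonal
component of a smooth proper family of varieties, the lattices form a local
system [16]. For general families, Petrov, Vaintrob and Vologodsky [17] proved
by reduction modulo $p$ that the connection has regular singularities and
quasi-unipotent local monodromy. We know of no earlier integrality result for
the global monodromy in this generality.

Let $A$ be a smooth and proper $\Bbb Z$-graded $DG$ algebra over a smooth
complex variety, and let $\gamma$ be a path from $s$ to $s'$. A perfect module
$x$ over $A_s$ defines a linear form $x_*$ on $HP_0(A_s)$. Our main result
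(Theorem 14 below) says, in its simplest case, that
$$x_*\big(\gamma_*^{-1}\,ch(y)\big)\in\Bbb Z$$
for every perfect module $y$ over $A_{s'}$. Neither module is assumed to
deform, even to first order. We deduce that every monodromy operator has
integral supertrace on $HP_*(A_s)$ (Theorem 15). For a constant path, and for
monodromy induced by a bimodule, these statements are contained in the
Riemann-Roch and Lefschetz formulas of Shklyarov [21] and Lunts [12]. We also
show that if a single fibre is a semiorthogonal component of a smooth
projective variety, then $HP_*$ has a flat lattice containing the Chern
characters of all perfect modules over all fibres (Theorem 17). This gives a
flat rational structure for all smooth and proper noncommutative deformations
of such categories.

We do not prove the lattice conjecture itself. For a general family our
results give no information on an irreducible local system which occurs with
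the same multiplicity in $HP_0$ and $HP_1$.

The method is to let modules have a small curvature, in the spirit of the
almost flat bundles of Connes, Gromov and Moscovici [2]. Such a module can be
moved a short distance along $\gamma$ at the cost of increasing its curvature.
The main point is that smoothness provides an operation which reduces the
curvature again, with constants that do not deteriorate under iteration, and
which multiplies the Chern character by $2\pi i$.

In Sect. 2 we construct $A_\infty$ models and cyclic cycles of controlled
growth. In Sect. 3 we define the Chern character of an almost flat module by
Quillen's formulas [18] and show that it is horizontal. Sect. 4 contains the
operation just mentioned. The integrality theorems are proved in Sect. 5.

\subhead 2\quad Convergent models of smooth and proper algebras \endsubhead

Let $S$ be a smooth connected affine complex variety and $R=\Cal O(S)$. Let $A$
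be a $DG$ algebra over $R$, cofibrant as a complex. We assume that $A$ is
{\it proper} and {\it smooth}, that is, perfect over $R$ and over
$A\otimes_RA^{op}$. Its relative Hochschild complex is then perfect over $R$.
So $HP_0(A)$ and $HP_1(A)$ are finitely generated, and since they carry
Getzler's flat connection $\nabla^{GM}$, they are vector bundles with fibres
$HP_*(A_t)$. The connection is invariant under $A_\infty$ quasi-isomorphisms
[17,20].

Fix a smooth path $\gamma:[0,1]\to S$ from $s$ to $s'$, and write $\gamma_*$ for
parallel transport. We may replace $S$ by an affine open set containing $s$ and
$s'$, and move $\gamma$ into it. Thus we may assume that $HP_*(A)$ is free and
that $A$ is homotopy equivalent to a free complex $V$ of finite total rank.
We transfer the product to an $A_\infty$ structure on $V$.

Let $\Omega$ be the graded dual of the bar construction of $V$. It is the
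completed free $R$-algebra on homogeneous generators $x_i$. The $A_\infty$
structure is a derivation $d$ of degree one, with $d^2=0$, which preserves the
augmentation ideal $I$. The {\it order} of a series is the least length of a
word occurring in it. Fix a compact neighbourhood $\Sigma$ of the path and put
$$\Big\Vert\sum a_ww\Big\Vert_\rho=\sum\sup_\Sigma\vert a_w\vert\,
\rho^{\,length(w)},\qquad 0<\rho\leq1.$$
We use the same notation for matrix coefficients, with the operator norm. The
norm and order of a derivation refer to its values on the generators. A series
is {\it convergent} if its norm is finite for some $\rho$. Commutators and
tensor products obey the Koszul sign rule, and $C$ denotes various constants.

A {\it curved module} is a graded free module $M$ of finite rank with an element
$\theta\in\Omega\otimes End\,M$ of degree one. We write
$\theta=\theta_0+\theta_+$, where $\theta_0$ is the constant term, and use the
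same notation for other series. We put
$$\nabla=d+[\theta,\ \,],\qquad F=d\theta+\theta^2.$$
If the curvature $F$ vanishes, $\theta$ is a left $A_\infty$ module. Similarly a
{\it bimodule} is a graded module $P$ with an element
$\tau\in\Omega^e\hat\otimes End\,P$ of degree one such that $d\tau+\tau^2=0$,
where $\Omega^e=\Omega\hat\otimes\Omega^{op}$. Its Hochschild cochain complex is
$C(P)=\Omega\hat\otimes P$ with the differential $b=d+\tau$, where $\Omega^e$
acts by left and right multiplication.

No unit conditions are imposed. These objects therefore describe the derived
categories of modules and bimodules over the unitalization
$V^+\simeq A^+\cong A\times R$ (see [11]), which is again smooth. The bar
resolution of $V^+$ is the union of its subbimodules of length less than $N$.
Since $V^+$ is a compact bimodule, one of these maps to $V^+$ by a split
epimorphism in the derived category. Hence there is an $N$ such that, for all
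$P$,
$$\text{every cocycle of order }\geq N\text{ in }C(P)\text{ is a coboundary.}
\tag 1$$
We need a quantitative form of (1).

\proclaim{Lemma 1} Let $P$ be a bimodule, free of finite rank. There is an
operator $h:I^N\otimes P\to\Omega\otimes P$ of degree $-1$, lowering the order
by at most $N$, such that $\Vert h\Vert_\rho\leq C\rho^{-N}$ and $e=bh+hb-1$
strictly raises the order.

Let $d'$ be any derivation preserving $I$ and $\tau'$ any element of
$\Omega^e\otimes End\,P$, both of degree one. Put $b'=d'+\tau'$ and
$e'=b'h+hb'-1$.

(a) If two pairs $(d',\tau')$ differ by terms of order $\geq k$ and norm $\leq c$,
then the difference of the two operators $e'$ raises the order by at least
$k-N-1$ and has norm at most $C\rho^{-N-1}c$.

(b) If $(d',\tau')$ is convergent and $e'$ strictly raises the order, then
$\Vert e'\Vert_\rho=O(\rho)$.
\endproclaim
\demo{Proof} Consider the right $DG$ $\Omega^e$-module $\Cal M=\Omega^e\otimes P$
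with differential $d+\tau$, and its submodule
$\Cal M_N=I^N\hat\otimes\Omega^{op}\otimes P$. The latter is free on the span
$P_N$ of the elements $w\otimes1\otimes p$ with $w$ of length $N$. The complex
$Hom_{\Omega^e}(\Cal M_N,\Cal M)=\Omega^e\otimes Hom(P_N,P)$ is the Hochschild
complex of a bimodule $\Omega^{op}\otimes Hom(P_N,P)$, and the inclusion $j$ is a
cocycle of order $N$ in it. By (1), $j$ is the coboundary of some matrix. Let $h$
be this matrix with the terms of total order $>N$ removed. Then $h$ is
polynomial, and its coboundary differs from $j$ by a matrix of total order $>N$.

Now tensor with $\Omega$ over $\Omega^e$. This turns $\Cal M$ and $\Cal M_N$ into
$C(P)$ and $I^N\otimes P$. A matrix acts by deleting the first $N$ letters of a
word and then multiplying on both sides. So a matrix of total order $k$ and
norm $c$ raises the order by at least $k-N$ and has operator norm at most
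$C\rho^{-N}c$. This proves the first assertion.

For any pair $(d',\tau')$ the commutator of $d'+\tau'$ with $h$ is
$\Omega^e$-linear. So $e'$ is also given by a matrix, which is found by evaluating
on $P_N$ and is an affine function of the pair. A change of order $k$ and norm $c$
in the pair changes this matrix by terms of order $\geq k-1$ and norm
$\leq C\rho^{-1}c$. Both (a) and (b) follow.
\enddemo

To\"en [22] showed that a smooth and proper algebra is determined by finitely
many of its operations. The next result sharpens this by giving a model which
is analytic in the sense of [4].

\proclaim{Proposition 2} After an automorphism of $\Omega$ preserving $I$, the
derivation $d$ is convergent.
\endproclaim
\demo{Proof} Identify derivations of $\Omega$ with $\Omega\otimes V[1]$ by their
values on generators. Then $[d',\ \,]=d'+\tau(d')$, where $\tau(d')$ is the Jacobian
matrix of $d'$. The linear map $\tau$ lowers the order by at most one, and
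$\Vert\tau(v)\Vert_{\rho'}\leq C\Vert v\Vert_\rho/(\rho-\rho')$ for $\rho'<\rho$.
Let $h$ be given by Lemma 1 for the bimodule $(V[1],\tau(d))$.

Put $k=3N+4$, and let $d_0$ be $d$ with the terms of order $\geq k$ removed.
Define $r_j=d_j^2$ and $d_{j+1}=d_j-hr_j$. Let $e_j$ be the operator $e'$ of the
pair $(d_j,\tau(d_j))$. Since $[d_j,r_j]=0$, we have
$$r_{j+1}=-e_jr_j+(hr_j)^2.$$
By induction and Lemma 1(a), $d_j-d$ has order $\geq k-N$, the operator $e_j$
strictly raises the order, and $r_j$ has order $\geq k+j$. So the $d_j$ tend
formally to a derivation $d'$ of square zero.

Put $\rho_j=\rho(1+2^{-j})$. We claim that for small $\rho$ one has
$\Vert r_j\Vert_{\rho_j}\leq\rho^{k-1}4^{-j}$ for all $j$. This is clear for $j=0$.
If it holds for all $i\leq j$, then for these $i$
$$\Vert hr_i\Vert_{\rho_i}\leq C\rho^{k-N-1}4^{-i},\qquad
\Vert\tau(hr_i)\Vert_{\rho_{i+1}}\leq C\rho^{k-N-2}2^{-i}.$$
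Lemma 1 gives $\Vert e_j\Vert_{\rho_{j+1}}\leq C\rho+C\rho^{k-2N-3}\leq1/8$, and we
have $\Vert(hr_j)^2\Vert_{\rho_{j+1}}\leq C\rho^{2k-2N-3}8^{-j}$. The constants do
not depend on $j$, so the claim follows. Thus $d'$ is convergent.

Finally let $\alpha=d'-d$ have order $l\geq2N+4$, and put $v=h\alpha$. From
$[d,\alpha]=-\alpha^2$ we get $[d,v]=\alpha+e\alpha+h(\alpha^2)$, which equals
$\alpha$ modulo order $l+1$. Since $v$ has order $\geq l-N\geq2$, the derivation
$\exp(v)\,d'\exp(-v)$ agrees with $d$ modulo order $l+1$. Repeating this step, we
obtain a formal automorphism which carries $d'$ to $d$.
\enddemo

From now on $d$ is convergent.

\proclaim{Lemma 3} Let $P$ be a convergent bimodule, free of finite rank. Then
$H=h(1+e)^{-1}$ is bounded for small $\rho$, lowers the order by at most $N$, and
satisfies $bH+Hb=1$ on $I^N\otimes P$. Every cochain with convergent coboundary
differs from a convergent cochain by a coboundary.
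\endproclaim
\demo{Proof} The first statement follows from Lemma 1(b), because $e$ commutes
with $b$. For the second, write $\phi=\phi'+\phi''$ with $\phi'$ polynomial and
$\phi''$ of order $\geq N$. Then $\phi-bH\phi''=\phi'+H(b\phi-b\phi')$.
\enddemo

We now recall the $X$ complex [3,18]. Let $\partial:\Omega\to\Omega^1$ be the
universal continuous derivation, regarded as even, and let
$\natural:\Omega^1\to\Omega^1_\natural$ be the quotient by commutators. Put
$\beta\natural(a\partial y)=[a,y]$ and
$$X=\Omega/R\oplus\Omega^1_\natural,\qquad
\delta(a,\omega)=(da+\beta\omega,\ \natural\partial a-d\omega).$$
Each summand has the nonempty words as a topological basis, where $wx_i$ stands
for $\natural(w\partial x_i)$ in the second. Let $X^m$ be the part spanned by
words of degree $m$.

By Quillen's theorem, $X$ is dual to the cyclic bicomplex of $V$. The two
summands are dual to the $b'$ and $b$ columns, and $\beta$ and $\natural\partial$
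are dual to the horizontal differentials. Thus a periodic cyclic chain is a
sequence $c=(c_m)$, zero for $m\ll0$, where $c_m$ is a linear form on $X^m$
supported on finitely many words. Its boundary is $c\delta$. We call $c$
{\it $L$-tame} if, for $m\geq1$, the form $c_m$ is supported on words of length
$\leq Lm$ and
$$\sup_\Sigma\vert c_m(w)\vert\leq L^m\lfloor m/2\rfloor!\,.$$
It is {\it tame} if it is $L$-tame for some $L\geq1$.

\proclaim{Lemma 4} Every homology class has a tame representative, and every
tame boundary is the boundary of a tame chain.
\endproclaim
\demo{Proof} Write $\delta=\delta_v+\delta_h$ with $\delta_v=(d,-d)$. Both $\Omega$
and $\Omega^1_\natural$ are complexes of the form $C(P)$, and words of large degree
are long. So Lemma 3 gives $m_0$ and a bounded $H$ such that
$\delta_vH+H\delta_v=1$ on $X^m$ for $m\geq m_0$.

Let $c$ be an even or odd chain such that $z=c\delta$ is tame. Put $c'_m=c_m$ for
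$m\leq m_0$ and
$$c'_{m+1}=(z_m-c'_m\delta_h)H\qquad(m\geq m_0).$$
By induction $(z_m-c'_m\delta_h)\delta_v=(z\delta)_{m-1}=0$, and hence $c'\delta=z$.
The cycle $c-c'$ is supported in degrees $>m_0$, so the same recursion shows that
it is a boundary.

Composing with $H$ increases the lengths in the support by at most $N$, and
multiplies the dual norm by at most a constant. The operator $\delta_h$ is
alternately $\beta$, of norm $\leq2$, and $\natural\partial$, of norm $\leq l$ on
words of length $l$. Hence $c'$ is tame.
\enddemo

\subhead 3\quad The Chern character of almost flat modules \endsubhead

We first write Getzler's connection on $X$, following the Cartan homotopy
formulas of [3,8]. Let $Y$ be a manifold. We extend scalars from $R$ to the
differential forms on $Y\times[0,1]$, using the path $t=\gamma(u)$. A fixed fibre
is the case of a constant path. Put $\bold d=d+d_{dR}$ and define $\delta$ with
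$\bold d$ in place of $d$. Then $\delta^2$ is induced by $\xi=\bold d^2$. This is an
even derivation, linear over forms and divisible by $du$. In particular any
expression containing $\xi$ twice is zero.

Define $\Psi:\Omega\to\Omega^1$, linear over forms, by
$$\Psi(x_i)=0,\qquad\Psi(ab)=\Psi(a)b+a\Psi(b)+\xi(a)\partial b.$$
Then $\sigma=[\bold d,\Psi]$ is a derivation. Put
$$\iota\natural(a\partial x_i)=a\xi(x_i),\qquad
T\natural(a\partial y)=(-1)^{\vert a\vert}\natural(a\sigma y),\qquad
J(a,\omega)=(\iota\omega,\ \natural\Psi a+T\omega).$$
By induction on the length of $y$,
$$\iota\natural(a\partial y)=a\xi(y)-\beta\natural(a\Psi y).\tag 2$$

\proclaim{Lemma 5} We have $(\delta-J)^2=0$.
\endproclaim
\demo{Proof} Since $J^2=0$, we need $[\delta,J]=\xi$. This amounts to
$$\gather
\iota\natural\partial+\beta\natural\Psi=\xi,\qquad
\natural\partial\iota+\natural\Psi\beta=\xi,\\
[\bold d,\natural\Psi]=T\natural\partial,\qquad[\bold d,\iota]=-\beta T,\qquad
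[\bold d,T]=0.
\endgather$$
The first identity is (2) with $a=1$. For the second, both sides send
$\natural(a\partial x_i)$ to $\natural(\xi a\,\partial x_i+a\,\partial\xi x_i)$. The
third is the definition of $T$. The fourth follows from (2) with $y=dx_i$, since
$\sigma x_i=-\Psi(dx_i)$. The last holds because $[\bold d,\sigma]=[\xi,\Psi]=0$.
\enddemo

Written out on words, $\iota+T$ and $\natural\Psi$ are the transposes of
Getzler's operators $b\{\dot m\}$ and $B\{\dot m\}$ for $V^+$, where $\dot m$ is the
derivative of the $A_\infty$ structure [5,20]. Thus the transpose of $\delta-J$ is
the boundary operator together with $\nabla^{GM}$. None of our operators shortens
words, and for small $\rho$ they all have norm $O(l^2)$ on words of length $l$. By
Cauchy's estimates $\nabla^{GM}$ preserves tameness, after shrinking $\Sigma$.

Let $\theta$ be a family of curved modules on a fixed graded vector space $M$,
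with smooth coefficients. We allow a connection form on the trivial bundle $M$
to be added to $\theta$. Put $\bold F=\bold d\theta+\theta^2$,
$E_r=\exp(-r\bold F)$ and $E=E_1$. With $Str$ the supertrace over $M$, define
$$\gather
a=Str\,E,\qquad\omega=\natural Str(E\partial\theta),\qquad
\mu=\natural Str\Big(E\Psi\theta+\int_0^1E_r\,\xi\theta\,\partial E_{1-r}\,dr\Big),\\
Ch(\theta)=(a,\ \mu-\omega).
\endgather$$
On a fixed fibre $\mu=0$, and this is Quillen's cocycle [18].

\proclaim{Proposition 6} We have $(\delta-J)Ch(\theta)=0$.
\endproclaim
\demo{Proof} Put $D=\bold d+[\theta,\ \,]$. Then
$$\gather
D\bold F=\xi\theta,\qquad D\xi\theta=\xi\bold F,\qquad
D\partial\theta=\partial\bold F,\qquad
\Psi\bold F=D\Psi\theta-\sigma\theta+\xi\theta\,\partial\theta,\\
DE=-\int_0^1E_r\,\xi\theta\,E_{1-r}\,dr,\qquad
\Psi E=-\int_0^1E_r(\Psi\bold F\,E_{1-r}+\xi\bold F\,\partial E_{1-r})\,dr.
\endgather$$
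Also $\beta\natural Str(U\partial U')=Str[U,U']$ for matrices $U,U'$. Using (2), we get
$$\align
\bold da-\beta\omega&=Str\,DE,\\
\iota\omega&=Str(E\xi\theta)-\beta\natural Str(E\Psi\theta),\\
\beta\mu&=\beta\natural Str(E\Psi\theta)-Str\,DE-Str(E\xi\theta).
\endalign$$
The sum of these three expressions is the first component of
$(\delta-J)Ch(\theta)$, and it is zero.

For the second component put $W=\int_0^1E_r\,\xi\bold F\,\partial E_{1-r}\,dr$. Since
$D\partial E_r=-[\partial\theta,E_r]$ modulo $du$, we have
$$\align
\natural\partial a+\bold d\omega+T\omega&=\natural Str(DE\,\partial\theta+E\sigma\theta),\\
\bold d\mu&=\natural Str(E\,D\Psi\theta+W+E\,\xi\theta\,\partial\theta+DE\,\partial\theta),\\
\natural\Psi a&=-\natural Str(E\,D\Psi\theta-E\sigma\theta+E\,\xi\theta\,\partial\theta+W).
\endalign$$
The first line is the sum of the other two, as required.
\enddemo

Fix a small $\rho$ and let $Y$ be oriented. Metrics on $M$ will be Hermitian,
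with the homogeneous parts orthogonal, and may depend smoothly on the point of
$Y$. We call $\theta$ {\it $\eta$-flat} if every point has a neighbourhood on which
either $F=0$, or $\theta$ is smooth in the norm $\Vert\ \Vert_\rho$ and
$\Vert F\Vert_\rho\leq\eta$ for some metric. No convergence is required in the first
case. {\it At infinity} will mean outside a compact set. If $\theta_+=0$ at
infinity, then $Ch(\theta)$ has compact support, because constants are zero in $X$.
We then put
$$\langle\theta,c\rangle=\sum_m\int_Yc_m(Ch(\theta)).$$

\proclaim{Lemma 7} Let $\eta\leq\eta_0=(\rho^L/2L)^2$, and let $\theta$ be $\eta$-flat
with $\theta_+=0$ at infinity. Then $\langle\theta,c\rangle$ converges absolutely for
$L$-tame $c$, and it vanishes if $c$ is also the boundary of an $L$-tame chain.
Suppose $\theta$ is such a family on $Y\times[u_0,u_1]$, and $c$ is a cycle such that
$c$, $\partial c/\partial u$ and $\nabla_u^{GM}c$ are $L$-tame. Then
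$$\frac d{du}\langle\theta_u,c\rangle=\langle\theta_u,\nabla_u^{GM}c\rangle.$$
\endproclaim
\demo{Proof} The difference $\bold F-F$ has positive degree as a differential form.
Each term of the component of $Ch(\theta)$ in $X^m$ contains $k\geq(m-3)/2$ factors
$\bold F$ and a coefficient at most $1/k!$. All but a bounded number of these factors
must equal $F$. So the component vanishes for large $m$ where $F=0$. Elsewhere its
part of length $\leq Lm$ has norm at most
$$Cm^C\eta^{m/2}/\lfloor m/2\rfloor!\,,$$
locally uniformly on $Y$. Its pairing with $c_m$ is therefore $O(m^C2^{-m})$. The same
estimate holds after applying any of the operators in $\delta-J$. We may thus apply
Stokes' theorem term by term to Proposition 6.
\enddemo

It is essential that $\eta_0$ depends neither on $Y$ nor on $M$. By Lemma 4 we can
choose tame cycles forming a basis of $HP_*(A)$, and tame chains expressing their
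covariant derivatives in this basis. We take $L$ large enough for these finitely
many chains, and we are free to increase it. Then $\langle\theta,\ \rangle$ defines a
linear form $[\theta]$ on $HP_*(A_t)$. It is invariant under homotopy, hence
independent of the auxiliary connection, and it is horizontal in families over
$\gamma$.

We extend the definition of $[\theta]$ in two steps. First call $\theta$
{\it admissible} if it is $\eta_0$-flat and, at infinity, $F=0$ and $\theta_0$ is
acyclic. Choose a smooth family $k\in End^{-1}M$, supported in the interior of
$\{F=0\}$, with $[\theta_0,k]=1$ at infinity. Put
$$\psi=1+\theta_+k,\qquad d+\theta^\flat=\psi^{-1}(d+\theta)\psi.\tag 3$$
At infinity $\psi=(d+\theta)k+k(d+\theta_0)$, so that $\theta^\flat=\theta_0$ there. We set
$[\theta]=[\theta^\flat]$. The possible $k$ form a convex set, and the construction
works with parameters. So $[\theta]$ is well defined, homotopy invariant and
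horizontal.

Secondly, a {\it cycle of type $(g,\eta)$} is a family $\theta$ with a metric such
that $\Vert F\Vert_\rho\leq\eta$ and such that, at infinity, there is a
$\Gamma\in\Omega\otimes End\,M$ of degree $-1$ with
$$\Vert\Gamma\Vert_\rho\leq g,\qquad\Vert\nabla\Gamma-1\Vert_\rho\leq1/4.$$
Here $\theta$, $F$, $\Gamma$ and $\nabla\Gamma$ are assumed smooth in the norm
$\Vert\ \Vert_\rho$. No uniform bound is imposed on $\theta_0$. The cycle is
{\it exact} if $F=0$ and $\nabla\Gamma=1$ at infinity. We always assume $g\geq1$,
$g^2\eta\leq1/100$ and $2\eta\leq\eta_0$. Exact cycles are admissible.

\proclaim{Lemma 8} Let $\theta$ be a cycle of type $(g,\eta)$. On the domain of
$\Gamma$ there is a smooth $\alpha$, vanishing where $F$ does, such that
$\Vert\alpha\Vert_\rho\leq2g\eta$ and $\theta+\alpha$ is flat. Let $\chi:Y\to[0,1]$ be smooth,
supported in this domain, and equal to $1$ at infinity. Then $\theta+\chi\alpha$ has
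curvature of norm $\leq2\eta$. At infinity it is flat and admits a $\Gamma'$ of norm
$\leq2g$ with $\nabla\Gamma'=1$.
\endproclaim
\demo{Proof} Starting from $\theta$, add successively $\alpha_j=-\Gamma F^{(j)}$, where
$F^{(j)}$ is the current curvature. Let $1+e_j$ be the current value of $\nabla\Gamma$.
The Bianchi identity gives
$$F^{(j+1)}=-e_jF^{(j)}+(\Gamma F^{(j)})^2,\qquad e_{j+1}=e_j+[\alpha_j,\Gamma].$$
By induction $\Vert F^{(j)}\Vert\leq2^{-j}\eta$ and $\Vert e_j\Vert\leq1/4+4g^2\eta$. So
$\alpha=\sum\alpha_j$ converges and $\theta+\alpha$ is flat. The sum is a holomorphic
function of $(\Gamma,F,e_0)$, so it is smooth. The limit $e_\infty$ is closed, and we
take $\Gamma'=\Gamma(1+e_\infty)^{-1}$. The curvature of $\theta+\chi\alpha$ is
$(1-\chi)F+(\chi^2-\chi)\alpha^2$.
\enddemo

For a cycle we set $[\theta]=[\theta+\chi\alpha]$. Any two choices are homotopic: move
the cutoffs outward, and then interpolate linearly between the two $\Gamma$. So
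$[\theta]$ is again well defined, homotopy invariant and horizontal. It is additive
in direct sums and changes sign under a shift of $M$. It vanishes if $\Gamma$ exists
on all of $Y$, since we can then take $\chi=1$ and make $\theta^\flat_+=0$ everywhere.

Let $\nu$ be a smooth family of degree one endomorphisms of a finite dimensional
graded space $P$, parametrized by an oriented manifold $Z$ of dimension $2n$.
Assume that $\nu$ is an acyclic differential at infinity. It defines a compactly
supported $K$-theory class, and we write $ind\,\nu$ for the integral of its Chern
character. By Bott periodicity, $ind\,\nu\in\Bbb Z$ if $Z$ is the product of a closed
stably parallelizable manifold and open discs. The basic example is the complex
$\nu_z=(z:\Bbb C\to\Bbb C)$ on $\Bbb D=\{\vert z\vert<2\}$. We orient $\Bbb D$ so that
$ind\,\nu_z=1$.

\proclaim{Lemma 9} The family $\theta+\nu$ on $M\otimes P$ satisfies
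$[\theta+\nu]=(2\pi i)^n\,ind\,\nu\cdot[\theta]$ in each of the following cases.

(a) $\nu=\nu_z$, and $\theta$ is an exact cycle or a flat admissible family.

(b) $\theta$ is a single flat module and $\theta+\nu$ is admissible.
\endproclaim
\demo{Proof} Outside a compact set $Z_0$ choose $k_\nu$ with $[\nu,k_\nu]=1$ and
$k_\nu^2=0$. In case (a) take $Z_0=\{\vert z\vert\leq1\}$ and $k_\nu=z^{-1}$. Outside $Z_0$
we have $P=P'\otimes P''$, where $P'=Ker\,\nu$ and $P''$ is a fixed two dimensional
contractible complex on which $\nu$ and $k_\nu$ act. After enlarging $Z_0$, choose a
graded connection on $P$ which outside $Z_0$ comes from one on $P'$. Denote the
curvatures by $\Theta$ and $\Theta'$. Then $Str\,e^{-\Theta}$ is supported in $Z_0$ and has
integral $(2\pi i)^nind\,\nu$.

Let $r:Z\to[0,1]$ be $0$ near $Z_0$ and $1$ at infinity. Let $\chi,\chi_1$ be cutoffs
on $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$, with $\chi=1$ near the support of
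$\chi_1$. Let $F$ be the curvature of $\theta$. Lemma 8, applied with $\Gamma=k_\nu$ where
$F\neq0$, replaces $\theta+\nu$ by $\theta+\nu-\chi(r)k_\nu F$. To this family apply (3) with
$\chi_1(r)k_\nu+(1-\chi_1(r))k$, where $k$ is a choice for $\theta$, zero in case (b).

Where $r=0$ the result is $\theta^\flat+\nu$. Its Chern character is
$Ch(\theta^\flat)\,Str\,e^{-\Theta}$, since terms containing $\nu$ raise the degree in $P$ and
have no trace. This gives the stated contribution.

Outside $Z_0$ the result is the tensor product of $P'$ with the pullback of a
family $\theta_r$ on $M\otimes P''$, parametrized by $Y\times[0,1]$. Pair $Ch(\theta_r)$ with a
cycle and integrate over $Y$. We get a function and a one-form on $[0,1]$. The
function is constant by Lemma 7 and is zero at $r=1$. The product of the one-form
with $Str\,e^{-\Theta'}$ has odd degree on $Z$. So this region contributes nothing.
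\enddemo

\subhead 4\quad Parallel transport of almost flat modules \endsubhead

To act on curved modules we use bimodules in a special form. In this section $R$
may be extended by variables $z$, $z^{-1}$ and $r$. Norms are then taken over
$\vert z\vert\leq2$, or $1/2\leq\vert z\vert\leq2$, and $0\leq r\leq1$. Lemmas 1 and 3 remain
valid.

A {\it kernel} is a flat module $(Q,\theta_Q)$ with a continuous algebra
homomorphism $\lambda:\Omega\to\Omega\otimes End\,Q$ such that $\lambda d=\nabla\lambda$. It
sends a curved module $(M,\theta)$ to $Q\otimes M$ with
$$Q(\theta)=\theta_Q+\lambda(\theta).$$
The curvature of $Q(\theta)$ is $\lambda(F)$, and $\nabla\lambda(\Gamma)=\lambda(\nabla\Gamma)$. The
{\it identity} kernel $\bold1$ has $Q=R$, $\theta_Q=0$ and $\lambda=id$. A {\it constant}
kernel is a convergent module with $\lambda(I)=0$.

For kernels $Q,Q'$ let $\Cal H^n(Q,Q')$ consist of the pairs $G=(f,\phi)$, where
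$f\in\Omega\otimes Hom(Q,Q')$ has degree $n$, and $\phi:\Omega\to\Omega\otimes Hom(Q,Q')$ is a
derivation of degree $n-1$ with respect to $\lambda'$ and $\lambda$. Put
$$DG=(\nabla f,\ [\nabla,\phi]-(-1)^n[f,\ \,]),\qquad G(\theta)=f+\phi(\theta).$$
Note that $G(\theta)$ depends only on $\theta_+$. Expanding $\phi(d\theta+\theta^2)$ gives
$$\nabla(G(\theta))=(DG)(\theta)-(-1)^n\phi(F).\tag 15$$
A cocycle $(f,\phi)$ of degree one is exactly a pair of off-diagonal entries, for
$\theta_{Q'}\oplus\theta_Q$ and $\lambda'\oplus\lambda$, making $Q'\oplus Q$ a kernel. So we can
form cones.

We consider only kernels built from $\bold1$ and constant kernels by shifts and
cones of convergent cocycles. For these, $\lambda(x_i)$ is block triangular with
diagonal blocks $x_i$ or $0$. Hence for small $\rho$ and words $w$ of length $l$ we have
$$\Vert\lambda(w)\Vert_\rho\leq C_\rho(1+l)^C\rho^l,$$
and likewise for a convergent $\phi$. So $\lambda$ and $\phi$ are bounded from the norm
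$\Vert\ \Vert_\rho$ to the norm $\Vert\ \Vert_{\rho/2}$. Recording $\phi$ by its values on the
generators, we also see that $\Cal H(Q,Q')=C(P)$ for a convergent bimodule $P$ of
finite rank. Thus Lemma 3 applies to it.

Call $Q$ {\it cellular} if it is built from constant kernels only. Then $\lambda(I)$
consists of strictly triangular matrices. So $\lambda$, and the derivations occurring
in $\Cal H(Q,Q)$, vanish on a power of $I$.

A bimodule is a flat module with coefficients in $\Omega^{op}$. We can therefore
apply a kernel to the diagonal bimodule $V^+$ and obtain a bimodule $Q(V^+)$.
This construction commutes with cones. It sends $\bold1$ to $V^+$, and the constant
kernel of the left module $V^+$ to the free bimodule $V^+\otimes V^+$.

\proclaim{Lemma 10} The map $G\mapsto G(V^+)$ is a quasi-isomorphism from
$\Cal H(Q,Q')$ to the complex of $A_\infty$ bimodule morphisms from $Q(V^+)$ to $Q'(V^+)$.
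\endproclaim
\demo{Proof} It is a chain map by (15), and it respects the short exact sequences
of a cone in either variable. So we may assume that each of $Q,Q'$ is $\bold1$ or
constant. Filter both complexes by the order in $\Omega$. The filtrations are
complete, and on the associated graded complexes $\lambda$ and $\lambda'$ become the
augmentation. The graded map is the identity of $gr\,\Omega\otimes Hom(Q,Q')$ tensored
with the Yoneda map, from $R\oplus Der(\Omega,R)[-1]=V^+$ to the endomorphism complex
of the right module $V^+$. The Yoneda map is a quasi-isomorphism.
\enddemo

Let $K$ be the cone of $z:\bold1\to\bold1$, so that $K(\theta)=\theta+\nu_z$. Call a kernel
{\it contractible} if $1=DG$ for a convergent $G$. The next argument is a form of
Mather's trick [14].

\proclaim{Proposition 11} There is a cellular kernel $Q$ over $R[z]$ such that
$Q(V^+)\cong K(V^+)$ in the derived category. For any such $Q$ there is a convergent
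cocycle $p\in\Cal H^0(Q,K)$ with the following properties. If $Q_r$ is the cone of
$rp$, then $Q_1$ is contractible, and $Q$ and $Q_r$ are contractible over
$R[z^{\pm1},r]$.
\endproclaim
\demo{Proof} By smoothness there is a bimodule $V^+\oplus B$ in the triangulated
subcategory generated by the free bimodule. The cone of its endomorphism
$z\oplus1$ is $K(V^+)$, which therefore lies in the same subcategory. By Lemmas 10
and 3, every morphism between bimodules coming from kernels is represented by a
convergent cocycle. So every object of this subcategory comes from a cellular
kernel. This gives $Q$, and we let $p$ represent the isomorphism. In each of the
stated cases the associated bimodule is acyclic. The complex $\Cal H$ of
endomorphisms is then acyclic, and Lemma 3 gives a convergent $G$.
\enddemo

Fix such a $Q$. Take $\rho$ so small that $d$, its derivatives along $\gamma$, and all
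these data satisfy the above estimates at every radius $\leq2\rho$. If $\theta$ is
parametrized by $Y$, then $Q(\theta)$ is parametrized by $Y\times\Bbb D$.

\proclaim{Lemma 12} Let $\theta$ be an exact cycle of type $(g,\eta)$ with
$\Vert\theta_+\Vert_\rho\leq a$. If $\eta$ is small enough in terms of $a$ and $g$, then
$Q(\theta)$ is a cycle and
$$[Q(\theta)]=2\pi i\,[\theta].$$
The same formula holds for any flat admissible family.
\endproclaim
\demo{Proof} Work at radius $\rho/2$, with a fixed metric on the kernels. The
curvature of $Q_r(\theta)$ has norm $\leq C\eta$. At infinity in $Y$ we have
$\nabla\lambda(\Gamma)=1$ and $\Vert\lambda(\Gamma)\Vert\leq Cg$. For $\vert z\vert>1/2$, the
contraction $G$ of $Q_r$ satisfies $\Vert G(\theta)\Vert\leq C(1+a)$ and, by (15),
$\Vert\nabla G(\theta)-1\Vert\leq C\eta$. These two open sets have compact complement, and
we patch $\lambda(\Gamma)$ and $G(\theta)$ by a partition of unity. Thus $Q_r(\theta)$ is a
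homotopy of cycles, and in the same way $Q(\theta)$ is a cycle.

For $r=1$ there is a contraction defined everywhere, so $[Q_1(\theta)]=0$. Since
$Q_0=K\oplus Q[1]$, we get $[Q(\theta)]=[K(\theta)]$, and Lemma 9(a) applies. If $\theta$ is flat
and admissible, so are all these families, and no estimates are needed.
\enddemo

We can now move a module along the whole path.

\proclaim{Proposition 13} Let $\theta^0$ be a smooth family of flat modules over
the fibre at $s$, parametrized by a closed oriented manifold $Y_0$. There are
constants $a,g$ with the following property. For every sufficiently small $\eta$
there are an $n$ and an exact cycle $\theta$ of type $(g,\eta)$ over the fibre at $s'$,
parametrized by $Y_0\times\Bbb D^n$, such that $\Vert\theta_+\Vert_\rho\leq a$ and
$$[\theta]=(2\pi i)^n\,[\theta^0]\circ\gamma_*^{-1}.$$
\endproclaim
\demo{Proof} By {\it rescaling} a metric on $M$ by $\kappa$ we mean multiplying the norm
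on $M^j$ by $\kappa^j$. This multiplies the norm of an operator of degree $j$ by
$\kappa^j$. We only use $1/8\leq\kappa\leq8$.

We first choose the constants. Let $U\in\Omega\otimes End\,M$ have degree $-1$, $1$ or $2$.
Since $Q$ is cellular, $\lambda(U_+)$ involves only finitely many coefficients of $U$,
and their degrees are bounded independently of $M$. They are multiplied by fixed
strictly triangular matrices. By scaling the blocks of $Q$ we can therefore fix a
metric on $Q$ such that
$$\Vert\lambda(U_+)\Vert_{2\rho}\leq\tfrac18\Vert U_+\Vert_\rho\tag 16$$
for all $M$, $t$ and $z$, even when the metric of $M$ is rescaled on the left hand
side only. Let $G=(f,\phi)$ be the contraction of $Q$ for $z\neq0$. For the same reason
there is a constant $C_1$ such that $\Vert f\Vert_{2\rho}\leq C_1$ and
$\Vert\phi(U)\Vert_{2\rho}\leq C_1\Vert U_+\Vert_\rho$, again with rescaling on the left.

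The family $Q(\theta^0)$ is flat, and it is convergent because it involves only
finitely many coefficients of $\theta^0$. Choose
$$a\geq1+4\Vert(\theta_Q)_+\Vert_{2\rho},\qquad g\geq8+8C_1(1+a),$$
so large that $\Vert Q(\theta^0)_+\Vert_\rho\leq a$ and $\Vert G(\theta^0)\Vert_\rho\leq g$. Let $\eta$
be small in terms of these constants. Call a family {\it good} if it is an exact
cycle of type $(g,\eta)$ with $\Vert\theta_+\Vert_\rho\leq a$. Then $Q(\theta^0)$ is good, and its
class is $2\pi i[\theta^0]$.

It now suffices to find an $\varepsilon>0$, independent of $Y$, $M$ and $u$, with the
following property. If $\theta$ is good at $\gamma(u)$ and $u\leq u'\leq u+\varepsilon$, there is
a good family on $Y\times\Bbb D$ at $\gamma(u')$ whose class is the transport of
$2\pi i[\theta]$.

The curvature $F$ of $\theta$ has compact support. Rescale the metric on $M$ by a
smooth function $\kappa$ on $Y$ which equals $1/8$ on this support and $8$ at infinity.
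Put $\theta'=Q(\theta)$. Its curvature is $F'=F_0+\lambda(F_+)$, and $F_0$ is an operator of
degree two. So (16) gives
$$\Vert\theta'_+\Vert_{2\rho}\leq a/2,\qquad\Vert F'\Vert_{2\rho}\leq\eta/8.$$
Since $\Gamma_0$ has degree $-1$, the element $\lambda(\Gamma)=\Gamma_0+\lambda(\Gamma_+)$ has norm
$\leq g/8$ at infinity in $Y$. For $\vert z\vert>1/2$ the element $G(\theta)$ has norm
$\leq C_1(1+a)\leq g/8$. Patching them we obtain $\Gamma'$ at infinity in $Y\times\Bbb D$, with
$$\Vert\Gamma'\Vert_{2\rho}\leq g/8,\qquad\Vert\nabla\Gamma'-1\Vert_{2\rho}\leq C_1\eta.$$
The same $\Gamma'$ can be used in Lemma 8 for the metric of Lemma 12, and the resulting
family does not depend on the metric. So $[\theta']=2\pi i[\theta]$.

Now keep $\theta'$ and $\Gamma'$ fixed and change only the derivation $d$, by moving from
$u$ to $u'$. For every series $U$,
$$\Vert(d_{\gamma(u')}-d_{\gamma(u)})U\Vert_\rho\leq C_2\varepsilon\Vert U_+\Vert_{2\rho},$$
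where $C_2$ depends only on $d$, $\gamma$ and $\rho$. Choose $\varepsilon$ so that
$C_2\varepsilon a\leq\eta/4$ and $C_1\eta+C_2\varepsilon g\leq1/4$. Then $\theta'$ is a family of
cycles of type $(g/2,\eta/2)$ over the whole interval $[u,u']$, so its class is
horizontal. At $u'$ apply Lemma 8. The result is an exact cycle of type $(g,\eta)$
whose nonconstant part has norm at most $a/2+g\eta\leq a$. It is good, as required.
\enddemo

\subhead 5\quad Integrality of the Gauss-Manin connection \endsubhead

Let $B$ be a smooth and proper $DG$ algebra over $\Bbb C$, let $W$ be a smooth affine
variety, and let $\Cal E$ be a perfect left module over $B\otimes\Cal O(W)$. The functor
$y\mapsto y\otimes_B\Cal E$ induces a map
$$\Cal E_*:HP_*(B)\longrightarrow HP_*(\Cal O(W))\cong H^*(W,\Bbb C).$$
The isomorphism is given by $(a_0,\dots,a_n)\mapsto a_0da_1\cdots da_n/n!$. Let $Y$ be a
closed, oriented, stably parallelizable manifold with a smooth map $f:Y\to W$. Fix a
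square root of $2\pi i$. We call
$$\ell(c)=(2\pi i)^{-\dim Y/2}\int_Yf^*\Cal E_*(c)$$
a {\it geometric} linear form on $HP_*(B)$. If $W$ and $Y$ are points and $\Cal E=x$,
this is the form $x_*$ of the introduction, and $x_*(ch\,y)$ is the Euler
characteristic of $y\otimes_Bx$.

\proclaim{Theorem 14} Let $A$ be a smooth and proper $DG$ algebra over a smooth
affine complex variety, and let $\gamma$ be a path from $s$ to $s'$. For every geometric
linear form $\ell$ on $HP_*(A_s)$ and every perfect right $A_{s'}$-module $y$,
$$\ell\big(\gamma_*^{-1}\,ch(y)\big)\in\Bbb Z.$$
\endproclaim
\demo{Proof} We may assume that $\dim Y$ is even, since $ch(y)$ is even.

We first express $\ell$ by a family of modules. The module $\Cal E$ is perfect over
$\Cal O(W)$. Transfer the action to a bounded complex of vector bundles, and add
complementary bundles with zero differential and zero action. We obtain a flat
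family on a fixed graded space $M$, parametrized by $W$.

Its Chern character induces $\Cal E_*$, up to a sign in each degree. Indeed, $Ch$
is natural for $A_\infty$ morphisms, so it suffices to treat the tautological module
of the $DG$ algebra $End(M\oplus\Bbb C)\otimes\Cal O(W)$. The inclusion of the corner
$\Cal O(W)$ is a Morita equivalence. On this corner the formula for $Ch$ reduces to
$\pm a_0da_1\cdots da_n/n!$. So the pullback $\theta^0$ to $Y$ satisfies
$[\theta^0]=\pm(2\pi i)^{\dim Y/2}\ell$.

Next we choose a cycle representing $ch(y)$. For the algebra $\Bbb C$ the dual bar
construction is $\Omega_{\Bbb C}=\Bbb C[x]$, with $\vert x\vert=1$ and $dx=-x^2$. The module
$y$ is a summand of a twisted complex over $V_{s'}$. Its projector lifts to an
$A_\infty$ morphism from $\Bbb C$ to the endomorphism algebra of this twisted complex
[19, Sect. 4]. Together these data are a $DG$ algebra homomorphism
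$$\lambda_y:\Omega_{s'}\longrightarrow\Omega_{\Bbb C}\otimes End\,P,$$
where $P$ is finite dimensional and the constant terms of the $\lambda_y(x_i)$ are
strictly triangular. The formulas $a\mapsto Str\,\lambda_y(a)$ and
$\natural(a\partial b)\mapsto\natural Str(\lambda_y(a)\partial\lambda_y(b))$ define a map of
$X$ complexes which takes $Ch(\theta)$ to $Ch(\lambda_y\theta)$.

Let $c^1$ be a tame cycle for $\Bbb C$ representing $ch(1)$, and let $c^y$ be its
pullback. On chains the pullback is the map induced by the projector, followed by
the trace map of twisted complexes. The trace map restricts to the identity on
$V_{s'}$, so it is inverse to the Morita isomorphism. Hence $c^y$ represents $ch(y)$.
The $\lambda_y(x_i)$ are polynomials, for reasons of degree. By triangularity, $x^m$ can
occur in $\lambda_y(w)$ only if $w$ has length at most $(m+1)\dim P$. So $c^y$ is tame.
Increase $L$ to accommodate $c^1$, $c^y$, and a tame chain expressing $c^y$ in our
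basis. Choose a metric on $P$, and then a small $\rho'$, such that
$\Vert\lambda_y(x_i)\Vert_{\rho'}\leq\rho$. Then $\lambda_y$ has norm at most one.

Now apply Proposition 13 to $\theta^0$, with $\eta$ small in terms of all these choices.
We obtain an exact cycle $\theta$ on $Y'=Y\times\Bbb D^n$. The family
$\vartheta=\lambda_y(\theta)$ is an exact cycle over $\Bbb C$ with the same bounds. It is
homotopic through admissible families to $\lambda_y(\theta^\flat)$, by scaling $k$ in (3).
Therefore
$$[\vartheta](c^1)=[\theta](c^y)=\pm(2\pi i)^{\dim Y'/2}\,\ell\big(\gamma_*^{-1}ch(y)\big).
\tag 17$$

It remains to compute the left hand side. Over $\Bbb C$ we can write down the kernel
of Proposition 11. Let $\Phi_1$ and $\Phi_0$ be the constant kernels of the one
dimensional modules $x$ and $0$, and let $\phi$ be the derivation with $\phi(x)=1$. Take
for $Q$ the direct sum of the cones of
$$(1,(z-1)\phi):\Phi_1\to\Phi_1,\qquad(z,(1-z)\phi):\Phi_0\to\Phi_0.$$
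Here $V^+=\Bbb C\times\Bbb C$. The two diagonal components of the bimodule $Q(V^+)$ are
cones of $z$, and the other two are cones of $1$. So $Q(V^+)\cong K(V^+)$.

Write $\vartheta=\vartheta_0+x\vartheta_1+\cdots$. Then $Q(\vartheta)=(x+\nu)\oplus\nu'$, where $\nu$ and
$\nu'$ are the mapping cones of $1+(z-1)\vartheta_1$ and $z+(1-z)\vartheta_1$, formed with
$\vartheta_0$. They do not involve $x$. In each summand we may replace $\Gamma$ by its
constant term, and then Lemma 8 changes only $\nu$ and $\nu'$. So we may assume that
$\nu$ and $\nu'$ are acyclic differentials at infinity. We have $[\nu']=0$ and
$[x](c^1)=\pm1$. By Lemmas 12 and 9(b),
$$2\pi i\,[\vartheta](c^1)=\pm(2\pi i)^{\dim Y'/2+1}\,ind\,\nu.$$
Comparing with (17), we find $\ell(\gamma_*^{-1}ch(y))=\pm ind\,\nu$. This is an integer
because $\nu$ is parametrized by $Y\times\Bbb D^{n+1}$.
\enddemo

To draw consequences we recall two standard facts. First, $HP_*$ is a symmetric
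monoidal functor on smooth and proper algebras and perfect bimodules [13]. So the
diagonal bimodule $\Delta$ of such an algebra $B$ gives an element
$ch(\Delta)\in HP_*(B)\otimes HP_*(B^{op})$ and a linear form $\Delta_*$, which are the
coevaluation and evaluation of a duality.

Secondly, for a constant algebra $B$ the K\"unneth isomorphism
$HP_*(A)\otimes HP_*(B)\to HP_*(A\otimes B)$ is horizontal. Indeed, the connection is
obtained from the cyclic complex of $A$ over $\Bbb C$, filtered by the ideals of the
diagonals in the powers of $S$ [6,17], and the Eilenberg-Zilber map respects this
filtration.

\proclaim{Theorem 15} Let $A$ be a smooth and proper $DG$ algebra over $S$. For
every $\gamma\in\pi_1(S,s)$,
$$tr(\gamma_*\mid HP_0(A_s))-tr(\gamma_*\mid HP_1(A_s))\in\Bbb Z.$$
\endproclaim
\demo{Proof} The left hand side equals $\Delta_*((\gamma_*\otimes1)ch(\Delta))$. Apply
Theorem 14 to the family $A\otimes A_s^{op}$ and the loop $\gamma^{-1}$, with $\ell=\Delta_*$
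and $y=\Delta$.
\enddemo

\proclaim{Corollary 16} Let $U$ be an irreducible representation of $\pi_1(S,s)$
whose Jordan-H\"older multiplicities in $HP_0(A_s)$ and $HP_1(A_s)$ are different.
Then $U$ is defined over the ring of integers of a number field, and all its Galois
conjugates have the same difference of multiplicities. In particular, if $HP_1=0$,
all monodromy operators have characteristic polynomials with integer coefficients.
\endproclaim
\demo{Proof} Write $HP_0-HP_1=\sum n_iU_i$, with distinct irreducible $U_i$ and
$n_i\neq0$. The image $\Cal R$ of $\Bbb Z[\pi_1]$ in $\prod End\,U_i$ spans this algebra over
$\Bbb C$. The bilinear form $\sum n_i\,tr(a_ib_i)$ is nondegenerate, and it is integral
on $\Cal R$ by Theorem 15. So $\Cal R$ lies between the lattice spanned by a basis chosen
in $\Cal R$ and the dual lattice. Hence $\Cal R$ is an order in a semisimple
$\Bbb Q$-algebra with complexification $\prod End\,U_i$, and the linear form
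$\sum n_i\,tr$ is defined over $\Bbb Q$. The assertions follow.
\enddemo

Finally suppose that the category of perfect $B$-modules is a semiorthogonal
component of the derived category of a smooth projective variety $\Cal X$. Then
$HP_*(B)$ is a direct summand of $H^*(\Cal X,\Bbb C)$. We call its intersection with
$\bigoplus_n(2\pi i)^{n/2}H^n(\Cal X,\Bbb Q)$ the {\it Betti structure} of $HP_*(B)$. Up to a
common scalar on the odd part, it is the image of rational topological $K$-theory.

\proclaim{Theorem 17} Let $A$ be a smooth and proper $DG$ algebra over $S$, and
suppose that one fibre $A_s$ is a semiorthogonal component of a smooth projective
variety. Then there is a local system $\Lambda$ of finitely generated subgroups
$\Lambda_t\subset HP_*(A_t)$, horizontal for the Gauss-Manin connection, with the
following properties.

(a) $\Lambda_t\otimes\Bbb C\cong HP_*(A_t)$ for all $t$.

(b) $\Lambda_t$ contains the Chern character of every perfect $A_t$-module.

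(c) $\Lambda_t\otimes\Bbb Q$ is the Betti structure whenever $A_t$ is a semiorthogonal
component of a smooth projective variety.
\endproclaim
\demo{Proof} Let $W\to\Cal X$ be an affine space bundle with affine total space, and let
$\Cal E$ be the pullback of the bimodule which embeds the perfect $A_s$-modules in the
derived category of $\Cal X$. Then $\Cal E_*$ is injective. By Serre's theorem on rational
stable homotopy, stably parallelizable manifolds span $H_*(W,\Bbb Q)$. So the
geometric forms attached to $\Cal E$ span the dual of $HP_*(A_s)$, and the Betti
structure is the set on which they are all rational. Dualizing perfect complexes,
we see that geometric forms also span the dual of $HP_*(A_s^{op})$.

Let $\Lambda_s$ be the set of $c\in HP_*(A_s)$ such that $\ell(\gamma_*c)\in\Bbb Z$ for all
geometric forms $\ell$ and all loops $\gamma$. It is invariant under monodromy, so it
defines a local system $\Lambda$. Property (b) is Theorem 14.

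For a geometric form $\ell'$ on $HP_*(A_t^{op})$ put
$c_{\ell'}=(1\otimes\ell')ch(\Delta)\in HP_*(A_t)$. If $\ell$ is geometric for $A_s$, then
$\ell\otimes\ell'$ is, up to sign, geometric for $A_s\otimes A_t^{op}$: take the products of the
varieties, modules and manifolds. Theorem 14, applied to $A\otimes A_t^{op}$ with
$y=\Delta$, shows that $c_{\ell'}\in\Lambda_t$.

For $t=s$ the classes $c_{\ell'}$ span $HP_*(A_s)$. On the other hand, $\Lambda_s$ is contained
in the lattice dual to a basis of geometric forms. This proves (a).

The Betti structure at $s$ contains $\Lambda_s$, and its dimension over $\Bbb Q$ is at most
$\dim HP_*(A_s)$. So it equals $\Lambda_s\otimes\Bbb Q$ and is spanned by the $c_{\ell'}$. If $t$ is
as in (c), the same argument with $t$ in place of $s$ shows that the Betti structure
at $t$ is spanned by the $c_{\ell'}$ at $t$ and has full dimension. These classes lie in
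$\Lambda_t$, which proves (c).
\enddemo

\Refs
\ref\key 1 \by A. Blanc \paper Topological K-theory of complex noncommutative spaces
\jour Compos. Math. \vol 152 \yr 2016 \endref
\ref\key 2 \by A. Connes, M. Gromov and H. Moscovici
\paper Conjecture de Novikov et fibr\'es presque plats
\jour C. R. Acad. Sci. Paris \vol 310 \yr 1990 \endref
\ref\key 3 \by J. Cuntz and D. Quillen \paper Cyclic homology and nonsingularity
\jour J. Amer. Math. Soc. \vol 8 \yr 1995 \endref
\ref\key 4 \by O. van Garderen
\paper Cyclic $A_\infty$ algebras and Calabi-Yau structures in the analytic setting
\jour arXiv:2306.00771 \endref
\ref\key 5 \by E. Getzler
\paper Cartan homotopy formulas and the Gauss-Manin connection in cyclic homology
\jour Israel Math. Conf. Proc. \vol 7 \yr 1993 \endref
\ref\key 6 \by D. Kaledin \paper Cyclic homology with coefficients
\jour Progr. Math. \vol 270 \yr 2009 \endref
\ref\key 7 \by L. Katzarkov, M. Kontsevich and T. Pantev
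\paper Hodge theoretic aspects of mirror symmetry
\jour Proc. Sympos. Pure Math. \vol 78 \yr 2008 \endref
\ref\key 8 \by M. Khalkhali \paper On Cartan homotopy formulas in cyclic homology
\jour Manuscripta Math. \vol 94 \yr 1997 \endref
\ref\key 9 \by M. Khalkhali
\paper Operations on cyclic homology, the $X$ complex, and a conjecture of Deligne
\jour Comm. Math. Phys. \vol 202 \yr 1999 \endref
\ref\key 10 \by A. Konovalov
\paper Nilpotent invariance of semi-topological K-theory of dg-algebras and the lattice conjecture
\jour arXiv:2102.01566 \endref
\ref\key 11 \by K. Lef\`evre-Hasegawa \paper Sur les $A_\infty$-cat\'egories
\jour arXiv:math/0310337 \endref
\ref\key 12 \by V. Lunts
\paper Lefschetz fixed point theorems for Fourier-Mukai functors and DG algebras
\jour J. Algebra \vol 356 \yr 2012 \endref
\ref\key 13 \by M. Marcolli and G. Tabuada
\paper Noncommutative numerical motives, Tannakian structures, and motivic Galois groups
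\jour J. Eur. Math. Soc. \vol 18 \yr 2016 \endref
\ref\key 14 \by M. Mather \paper Counting homotopy types of manifolds
\jour Topology \vol 4 \yr 1965 \endref
\ref\key 15 \by R. Nest and B. Tsygan \paper On the cohomology ring of an algebra
\jour Progr. Math. \vol 172 \yr 1999 \endref
\ref\key 16 \by A. Perry
\paper The integral Hodge conjecture for two-dimensional Calabi-Yau categories
\jour Compos. Math. \vol 158 \yr 2022 \endref
\ref\key 17 \by A. Petrov, D. Vaintrob and V. Vologodsky
\paper The Gauss-Manin connection on the periodic cyclic homology
\jour Selecta Math. \vol 24 \yr 2018 \endref
\ref\key 18 \by D. Quillen \paper Algebra cochains and cyclic cohomology
\jour Publ. Math. IHES \vol 68 \yr 1988 \endref
\ref\key 19 \by P. Seidel \book Fukaya categories and Picard-Lefschetz theory
\publ European Mathematical Society \yr 2008 \endref
\ref\key 20 \by N. Sheridan \paper Formulae in noncommutative Hodge theory
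\jour J. Homotopy Relat. Struct. \vol 15 \yr 2020 \endref
\ref\key 21 \by D. Shklyarov \paper Hirzebruch-Riemann-Roch-type formula for DG algebras
\jour Proc. London Math. Soc. \vol 106 \yr 2013 \endref
\ref\key 22 \by B. To\"en \paper Finitude homotopique des dg-alg\`ebres propres et lisses
\jour Proc. London Math. Soc. \vol 98 \yr 2009 \endref
\endRefs
\enddocument
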